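# Soliton resolution without symmetry for the shifted wave equation on hyperbolic space and the cubic wave equation on $\mathbb R^{1+3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution in continuous time, with no symmetry or size restriction, for the energy-subcritical focusing shifted wave equation on $\mathbb H^n$, for $3\le n\le5$ and powers $p>2$. For the cubic equation on $\mathbb H^3$ it holds for every global solution. For the focusing cubic wave equation on $\mathbb R^{1+3}$, we deduce a decomposition into self-similar solutions and radiation, both at every blow-up point and for every global solution with compactly supported data. At the energy-critical power we prove nonradial scattering in the defocusing case, as conjectured by Shen, and below the ground-state threshold in the focusing case.

## 1. Introduction

### 1.1 Setting

Throughout, $3\le n\le5$, $\rho=\frac{n-1}2$ and $2<p\le p_c=\frac{n+2}{n-2}$. Put $L=-\Delta_{\mathbb H^n}-\rho^2$, $D=\sqrt L$ and $P=\partial_t^2+L$. We study real solutions of
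$$Pu=F(u)+G,\qquad F(u)=\zeta|u|^{p-1}u,\quad \zeta=\pm1. \tag{1}$$
The main case is $G=0$. We allow $G\in L^1_tL^2_x$ for the Euclidean application.

Let $H=H^{0,1}$ be the completion of $C_c^\infty(\mathbb H^n)$ under $\|f\|_H=\|Df\|_2$. Let $\mathcal H=H\times L^2$, with norm $\|\cdot\|$, and let $S(t)$ be the unitary free group on $\mathcal H$. Write $\vec u=(u,u_t)$ and $Y(I)=L^p(I;L^{2p})$. A *solution* is continuous in $\mathcal H$, lies in $Y$ on compact intervals, and satisfies Duhamel's formula. Its energy
$$E(\vec u)=\tfrac12\|\vec u\|^2-\tfrac{\zeta}{p+1}\|u\|_{p+1}^{p+1}$$
satisfies $dE/dt=\int Gu_t$.

A *soliton* is a nonzero stationary solution $Q$ of (1) with $G=0$. We write $\vec Q=(Q,0)$. Let $K$ be the best constant in $K\|f\|_{p+1}^2\le\|f\|_H^2$, and put
$$N_*=K^{\frac{p+1}{p-1}},\qquad E_*=\tfrac{p-1}{2(p+1)}N_*.$$
Testing the equation against $Q$ shows that there are no solitons if $\zeta=-1$, and that $E(\vec Q)=\frac{p-1}{2(p+1)}\|Q\|_H^2\ge E_*$ if $\zeta=1$. Focusing solitons exist for $p<p_c$, and for $p=p_c$ when $n\ge4$ [MS]. For $n=p=3$ there are infinitely many radial ones [BBMW], the first being $\sqrt2/\cosh r$.

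### 1.2 Previous results

*Hyperbolic space.* Shen and Staffilani [SS] proved scattering for the defocusing subcritical equation. For $p=p_c$, Shen [S1] proved it for radial data and conjectured it for all data in $\mathcal H$. He studied the radial focusing problem on $\mathbb H^3$ in [S2]. Lawrie, Oh and Shahshahani [LOS] proved nonradial defocusing critical scattering on $\mathbb H^3$ when the linear operator has a spectral gap, which excludes (1).

*Soliton resolution.* For the Euclidean energy-critical wave equation it is known for radial solutions [DKM, JL]. Without symmetry it is known along one sequence of times [DJKM], and for all times only under restrictions on the solitons that occur (see [CHS] and its references). For high-dimensional NLS, Tao [Tao] obtained a compact attractor without identifying its elements.

*The Euclidean cubic equation.* Merle and Zaag [MZ2] proved resolution into self-similar solutions at blow-up points in one dimension, and later for radial solutions away from the origin; see the survey [Z]. At the conformal power, which is cubic on $\mathbb R^{1+3}$, they found the blow-up rate [MZ1]. At this power their Lyapunov functional dissipates only on the light cone, so it does not directly force limits to be self-similar. Special families of asymptotically self-similar global solutions are constructed in [DZ, DN].

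### 1.3 New results

**Theorem 1 (soliton resolution).** *Let $u$ solve (1) on $[0,\infty)$, and assume one of the following:*

* *(a) $p\le1+\frac4{n-1}$ and $\sup_t|E(\vec u(t))|<\infty$ (the latter is automatic if $G=0$);*
* *(b) $p<p_c$ and $\sup_t\|\vec u(t)\|<\infty$;*
* *(c) $p=p_c$ and $\sup_t\big(\|\vec u(t)\|+\|u\|_{Y([t,t+1])}\big)<\infty$.*

*Then $\vec u$ is bounded in $\mathcal H$, its energy has a limit $E_\infty$, and there is a free wave $v$ with the following property. **Every** sequence $t_k\to\infty$ has a subsequence along which*
$$\Big\|\vec u(t_k)-\vec v(t_k)-\sum_{j=1}^J\vec Q_j\circ(g_k^j)^{-1}\Big\|\longrightarrow0. \tag{2}$$
*Here $J\ge0$, the $Q_j$ are solitons, and the $g_k^j$ are isometries with $d(g^i_ko,g^j_ko)\to\infty$ for $i\ne j$, where $o$ is the origin. Moreover $E_\infty=\frac12\|\vec v\|^2+\sum_jE(\vec Q_j)$.*

In particular, the distance in $\mathcal H$ from $\vec u(t)-\vec v(t)$ to the set of sums of at most $E_\infty/E_*$ solitons tends to zero as $t\to\infty$. This is the continuous-time formulation used in [JLS]. To my knowledge, Theorem 1 is the first such result for arbitrary large nonradial solutions of a conservative wave equation with a pure power nonlinearity.

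**Theorem 2 (scattering).** *Let $G=0$ and $2<p\le p_c$. Suppose that $\zeta=-1$, or that $\zeta=1$, $E(\vec u(0))<E_*$ and $\|u(0)\|_H^2<N_*$. Then $u$ is global and scatters in $\mathcal H$ in both time directions.*

The case $\zeta=-1$, $p=p_c$ is the conjecture of [S1].

Next let $w$ solve $\Box w=w^3$ on $\mathbb R^{1+3}$, where $\Box=\partial_t^2-\Delta$, with $H^1\times L^2$ data at time $t_0$. We consider $w$ on its maximal influence domain. Let $\chi(t)$ be smooth, equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+\varepsilon$, with $\varepsilon$ less than the local existence time. After a space-time translation, consider either of two situations.

* **Global case.** The data are compactly supported in $\{|x|<t_0\}$ and $w$ is global forward in time. Put $U(\tau,r,\omega)=e^{\tau}(\chi w)(e^\tau\cosh r,\,e^\tau\omega\sinh r)$.
* **Blow-up case.** The origin is any point of the blow-up surface, characteristic or not. Put $U(\tau,r,\omega)=e^{-\tau}(\chi w)(-e^{-\tau}\cosh r,\,e^{-\tau}\omega\sinh r)$.

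Solitons $Q$ on $\mathbb H^3$ correspond to self-similar solutions $(t^2-|x|^2)^{-1/2}Q$ in the cone. Isometries correspond to Lorentz transformations.

**Theorem 3 (the cubic equation on $\mathbb R^{1+3}$).** *In both cases $U$ satisfies the conclusion of Theorem 1 as $\tau\to\infty$, with $n=p=3$ and $\zeta=1$. One has $J=0$ if and only if $\chi w$ is in $L^4$ of the cone. In particular, every sequence $\lambda_k\to\infty$ (respectively $\lambda_k\to0$) has a subsequence along which $\lambda_kw(\lambda_kt,\lambda_kx)$ converges in $H^1_{\rm loc}$ of the open cone to a self-similar solution, possibly zero.*

These theorems rest on the following rigidity statement.

**Theorem 4 (nonradiative solutions are stationary).** *Let $U$ solve (1) on $\mathbb R$ with $G=0$. Suppose $S(-t_j^\pm)\vec U(t_j^\pm)\rightharpoonup0$ in $\mathcal H$ along some sequences $t_j^\pm\to\pm\infty$. If $p=p_c$, suppose also that $\{U(t)\}$ is tight in the sense of §2. Then $U$ is independent of $t$.*

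We do not claim that $J$ or the $Q_j$ are independent of the subsequence. For the Euclidean critical equation, the fixed-profile statement is false [CHS]. For $p=p_c$ above the threshold, (c) remains a hypothesis.

To prove Theorem 4, we map $\mathbb R\times\mathbb H^n$ conformally onto a diamond in Minkowski space. Absence of radiation implies that $U(t+h)-U(t)$, extended by zero, still solves a wave equation across the boundary of the diamond. The Carleman estimate of Kenig, Ruiz and Sogge then forces it to vanish. The reduction to nonradiative solutions follows the strategy of [DKM], and the double Duhamel argument is adapted from [Tao]. Related unique continuation results appear in [IK, ASS].

## 2. Tools

**Sobolev inequalities.** We have continuous embeddings $H\subset L^r$ for $2<r\le2^*=\frac{2n}{n-2}$, and $H\subset H^1+W^{1,r}$ for $2<r<\infty$ [APV, §3]. Hence, for unit balls $B_i$ with bounded overlap,
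$$\sum_i\|f\|_{H^1(B_i)}^r\lesssim\|f\|_H^r\qquad(r>2). \tag{3}$$
Let $2<r_1<r<2^*$. Combining (3) with the local Sobolev and Hölder inequalities gives two facts.

* **(S1)** If $f_k$ is bounded in $H$ and $\sup_x\|f_k\|_{L^2(B(x,1))}\to0$, then $\|f_k\|_r\to0$. Indeed, $\|f\|_r^r\lesssim\sup_i\|f\|_{L^r(B_i)}^{r-r_1}\|f\|_H^{r_1}$ if the $B_i$ cover $\mathbb H^n$.
* **(S2)** A shell $A=\{a<|x|\le a+\delta\}$ meets each unit ball in measure $O(\delta)$. So $\|1_Af\|_r\lesssim\delta^{1/r-1/2^*}\|f\|_H$, uniformly in $a$.

Call a family *tight* if it is bounded in $H$ and $\sup_f\|f1_{|f|>\Lambda}\|_{p+1}\to0$ as $\Lambda\to\infty$. If $p<p_c$, every bounded family is tight. Finite sums of tight families are tight. For tight families, truncation at height $\Lambda$ upgrades the smallness in (S1) and (S2) to smallness in $L^{p+1}$.

**Strichartz estimates** [S1, §3]. Call $(a,b)$ admissible if $2<a,b<\infty$ and $\frac1a+\frac nb\ge\frac n2-1$. Then, for $t_0\in I$,
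$$\|u\|_{L^a(I;L^b)}+\sup_I\|\vec u\|\lesssim\|\vec u(t_0)\|+\|Pu\|_{L^1(I;L^2)}. \tag{4}$$
The pair $(p,2p)$ is admissible and $\|F(u)\|_{L^1L^2}=\|u\|_Y^p$. This gives the usual local theory. A solution continues as long as its $Y$ norm is finite, and for $p<p_c$ the existence time depends only on the norms of the data and of $G$. For a small fixed $\theta>0$, Hölder's inequality gives
$$\|u\|_Y\le\|u\|_{L^\infty L^{p+1}}^\theta\|u\|_Z^{1-\theta}, \tag{5}$$
where $Z=L^aL^b$ is admissible and $a=p(1-\theta)$.

**Dispersive estimates** [Tat, Theorem 3], [WZ]. For $2\le q<\infty$ and $\sigma=(n+1)(\frac12-\frac1q)$,
$$\|\cos(tD)f\|_q\lesssim(\sinh|t|)^{-(n-1)(\frac12-\frac1q)}\|(1-\Delta)^{\sigma/2}f\|_{q'}. \tag{6}$$
The same bound holds for $D^{-1}\sin(tD)$, with an extra factor $(1+|t|)^{2/q}$.

For $q=2p$ we have $\sigma\le\frac{2(n+1)}{n+2}<2$. Put $W=W^{1,(2p)'}$. Call elements of $(C_c^\infty)^2$ *test pairs*. For $|t|\ge\tau>0$ and a test pair $\vec\phi$, (6) gives
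$$|\langle\cos(tD)f,g\rangle|\le C_\tau e^{-c|t|}\|f\|_W\|g\|_W,\qquad
|\langle S(t)(0,f),\vec\phi\rangle|\le C_{\tau,\phi}e^{-c|t|}\|f\|_W. \tag{7}$$
The last constant is unchanged when $\vec\phi$ is composed with an isometry. By (6) and density, every free wave $v$ satisfies, for $|t_k|\to\infty$ and arbitrary isometries $g_k$,
$$\vec v(t_k)\circ g_k\rightharpoonup0,\qquad\|v(t_k)\|_{p+1}\to0,\qquad \vec v(t_k)\to0\ \text{in }H^1_{\rm loc}\times L^2_{\rm loc}. \tag{8}$$
Finally, split $u\in H^1+W^{1,r}$ with $r=\frac{2p^2}{2p-1}\in(2,p+1)$. Hölder's inequality gives
$$\|F(u)\|_W\lesssim\|u\|_{2p}^{p-1}\|u\|_H+\|u\|_H^p. \tag{9}$$

**The conformal map.** In polar coordinates $x=(r,\omega)$, put
$$\Omega=\frac2{\cosh t+\cosh r},\qquad y=(y_0,y')=\Omega\,(\sinh t,\ \omega\sinh r).$$
Then $y_0\pm|y'|=2\tanh\frac{t\pm r}2$. So $y$ maps $\mathbb R\times\mathbb H^n$ onto the diamond $\{|y_0|+|y'|<2\}$, and it pulls the Minkowski metric back to $\Omega^2(-dt^2+g_{\mathbb H^n})$. Since $P$ is the conformal wave operator,
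$$P(\Omega^\rho\varphi)=\Omega^{\rho+2}\Box\varphi,\qquad dy=\Omega^{n+1}dt\,d\mu. \tag{10}$$

## 3. Rigidity

In this section $q=\frac{2(n+1)}{n-1}$, so that $\frac1{q'}=\frac1q+\frac2{n+1}$. We use the uniform Sobolev inequality [KRS, Theorem 2.1]: for Schwartz functions $f$ on $\mathbb R^{1+n}$,
$$\|f\|_q\le C_0\|(\Box+\alpha\cdot\nabla+\beta)f\|_{q'}\qquad\text{for all }\alpha\in\mathbb C^{1+n},\ \beta\in\mathbb C. \tag{11}$$
We need its unique continuation consequence for solutions that are only in $L^q$.

**Lemma 5.** *Let $\Pi=\{y_1>a_0\}\subset\mathbb R^{1+n}$. Suppose $f\in L^q(\Pi)$ vanishes outside a bounded set and $\Box f=Vf$ in $\mathcal D'(\Pi)$, with $V\in L^{(n+1)/2}(\Pi)$. Then $f=0$.*

*Proof.* Write $s=y_1$. The Fourier transform in the other variables turns $\Box$ into $\nu-\partial_s^2$, where $\nu=\eta_2^2+\dots+\eta_n^2-\eta_0^2$. For $\lambda>0$, let $T_\lambda$ act by convolution in $s$ with the fundamental solution
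$$k_\lambda(s,\nu)=\frac{e^{-\sqrt\nu|s|}}{2\sqrt\nu}\quad(\nu>\lambda^2),\qquad k_\lambda(s,\nu)=1_{s<0}\frac{\sinh(\sqrt\nu s)}{\sqrt\nu}\quad(\nu<\lambda^2).$$
Since $e^{\lambda s}k_\lambda\in L^1_s$, the operator $e^{\lambda s}T_\lambda e^{-\lambda s}$ is the multiplier $(\nu+(\xi+i\lambda)^2)^{-1}$, where $\xi$ is dual to $s$. This symbol times any Schwartz function is integrable. Cut off the frequencies $|\xi|\lesssim\epsilon$ smoothly, apply (11), and let $\epsilon\to0$ using Fatou's lemma. This gives
$$\|e^{\lambda s}T_\lambda g\|_q\le C\|e^{\lambda s}g\|_{q'}\qquad(g\in C_c^\infty),$$
with $C$ independent of $\lambda$.

Suppose $f_0,g,g_1\in C_c^\infty$, $\Box f_0=g+\partial_sg_1$, and $g_1$ is supported in $\{s\le a\}$. Then $f_0=T_\lambda g+\partial_sT_\lambda g_1$. For $s>0$ we have $-\partial_sk_\lambda=\lambda k_\lambda+\int_\lambda^\infty k_\kappa\,d\kappa$. Hence
$$-\partial_sT_\lambda g_1=\lambda T_\lambda g_1+\int_\lambda^\infty T_\kappa g_1\,d\kappa\qquad\text{on }\{s>a\}.$$
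For $b>a$ and $\kappa\ge\lambda$,
$$\|e^{\lambda(s-b)}T_\kappa g_1\|_{L^q(s>b)}\le\|e^{\kappa(s-b)}T_\kappa g_1\|_q\le Ce^{-\kappa(b-a)}\|g_1\|_{q'}.$$
Therefore
$$\|e^{\lambda(s-b)}f_0\|_{L^q(s>b)}\le C\|e^{\lambda(s-b)}g\|_{q'}+\frac{2C}{b-a}\|g_1\|_{q'}. \tag{12}$$
By mollification, (12) holds for compactly supported $f_0\in L^q$ and $g,g_1\in L^{q'}$.

Suppose $f\neq0$, and let $b^*$ be the supremum of $s$ on its support. Choose $a_0<a<b<b^*$ with $C\|V\|_{L^{(n+1)/2}(b<s<b^*)}\le\frac12$. Let $\chi(s)$ vanish near $(-\infty,a_0]$ and equal $1$ for $s\ge a$. Then
$$\Box(\chi f)=(\chi V+\chi'')f-2\partial_s(\chi'f).$$
Apply (12) and absorb the contribution of $Vf$ on $\{s>b\}$. It follows that $\|e^{\lambda(s-b)}f\|_{L^q(s>b)}$ stays bounded as $\lambda\to\infty$. So $f=0$ for $s>b$, a contradiction. ∎

**Proof of Theorem 4.** Let $\mathcal E_R=\{(t,x):|x|>|t|-R\}$.

*Step 1: $1_{\mathcal E_R}U\in Y(\mathbb R)$ for every $R$.* We treat $t\ge0$; negative times are symmetric. Given $t_1\ge0$, let $\tilde U_R$ solve $P\tilde U_R=1_{\mathcal E_R}F(U)$ with data $\vec U(t_1)$ at time $t_1$. By finite speed of propagation, $\tilde U_R=U$ on $\mathcal E_R\cap\{t\ge t_1\}$.

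Take $t_1=0$, and let $U_L$ be the free wave with data $\vec U(0)$. By (4),
$$\|1_{\mathcal E_R}U\|_{Y([0,T])}\le\|1_{\mathcal E_R}U_L\|_Y+C\|1_{\mathcal E_R}U\|_{Y([0,T])}^p.$$
The first term on the right tends to $0$ as $R\to-\infty$. By continuity in $T$, the claim holds for very negative $R$.

It now suffices to pass from $R$ to $R+\delta$, with $\delta>0$ independent of $R$. Let $M=\sup_j\|\vec U(t_j^+)\|<\infty$. Choose $t_1=t_j^+$ so large that $\|1_{\mathcal E_R}U\|_{Y([t_1,\infty))}\le1$. Put $A=\mathcal E_{R+\delta}\setminus\mathcal E_R$ and $X(T)=\|1_AU\|_{Y([t_1,T])}$. By (4), the $Z$ and $L^\infty\mathcal H$ norms of $\tilde U_{R+\delta}$ on $[t_1,T]$ are $\lesssim M+1+X(T)^p$.

Apply (5) to $1_AU=1_A\tilde U_{R+\delta}$. Estimate the $L^\infty L^{p+1}$ factor by (S2), applied to $\tilde U_{R+\delta}$ if $p<p_c$ and to the tight family $\{U(t)\}$ if $p=p_c$. We obtain
$$X(T)\le\epsilon(\delta)\big(M+1+X(T)^p\big),$$
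where $\epsilon(\delta)\to0$ as $\delta\to0$, independently of $R$, $t_1$ and $T$. If $\epsilon(\delta)(M+2)<1$, continuity gives $X(T)\le1$ for all $T$. This proves the claim.

Thus on $\mathcal E_R$ the function $U$ agrees with a linear solution whose source is in $L^1(\mathbb R;L^2)$. By (4),
$$1_{\mathcal E_R}U_t\in L^\infty L^2,\qquad U\in L^s(\mathcal E_R)\quad\text{for }2<s\le\tfrac{2(n+1)}{n-2}. \tag{13}$$

*Step 2: there are no boundary terms at infinity.* Fix $a_0>0$ and $\varphi\in C_c^\infty(\{y_1>a_0\})$. The support of $\varphi$ may cross the boundary of the diamond. Put $\phi=\Omega^\rho\,\varphi\circ y$. Since $y_1>a_0$ implies $e^r>\frac{a_0}2e^{|t|}$, the function $\phi$ is supported in some $\mathcal E_R$. We have $|\phi|\lesssim\Omega^\rho\in L^{p+1}_{t,x}$ and, by (10), $|P\phi|\lesssim\Omega^{\rho+2}\in L^1L^2$.

We claim that $\vec\phi(0)\in\mathcal H$. At $t=0$ we have $|\phi_t|\lesssim\Omega^{\rho+1}\in L^2$. Also $P\Omega^\rho=0$ gives $L\Omega^\rho=\frac\rho2\Omega^{\rho+1}$ at $t=0$. Hence, for $g\in C_c^\infty(\mathbb H^n)$,
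$$\|\Omega^\rho g\|_H^2=\int\big(|\nabla g|^2+\tfrac\rho2\Omega g^2\big)\Omega^{2\rho}d\mu,\qquad \Omega^{2\rho}d\mu\lesssim dr\,d\omega.$$
At $t=0$ the function $\varphi\circ y$ is bounded, and its gradient is $O(e^{-r})$. So the cutoffs $\chi(r/j)\phi(0)$, with $\chi\in C_c^\infty$ equal to $1$ near $0$, form a Cauchy sequence in $H$. This proves the claim.

It follows that $S(-t)\vec\phi(t)$ converges strongly as $t\to\pm\infty$. By hypothesis, then, $\langle\vec U(t_j^\pm),\vec\phi(t_j^\pm)\rangle\to0$. Integrating $\frac d{dt}\langle\vec U,\vec\phi\rangle$ from $t_j^-$ to $t_j^+$ and letting $j\to\infty$ gives
$$\iint\big(U_tP\phi+F(U)\phi_t\big)\,dt\,d\mu=0.$$
The same identity holds for $\phi(t-s)$. Integrate it over $0\le s\le h$, and put $f=U(\cdot+h)-U$. Then
$$\iint fP\phi=\iint Vf\phi,\qquad|V|\le p\big(|U(\cdot+h)|+|U|\big)^{p-1}, \tag{14}$$
where $Vf=F(U(\cdot+h))-F(U)$. All these integrals converge absolutely, by Step 1 and (13).

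*Step 3: unique continuation.* Put $\tilde f=\Omega^{-\rho}f$ and $\tilde V=\Omega^{-2}V$ on the diamond, and extend both by zero. By (10) and (14), $\Box\tilde f=\tilde V\tilde f$ on $\{y_1>a_0\}$. This change of variables preserves the $L^q$ norm of $f$ and the $L^{(n+1)/2}$ norm of $V$. Both $q$ and $(p-1)\frac{n+1}2$ lie in the range of (13). Lemma 5 therefore gives $\tilde f=0$ on $\{y_1>a_0\}$. Since $a_0>0$ and the spatial direction are arbitrary, $f=0$. ∎

## 4. Radiation and limiting solutions

Let $u$ solve (1) on $[0,\infty)$. Call a sequence $t_k\to\infty$ *tempered* if there is $C$ such that, for all $k$, all $T\ge1$ and $I=[t_k-T,t_k+T]\cap[0,\infty)$,
$$\sup_I\|\vec u\|+\|u\|_{Y(I)}\le CT^C,\qquad\int_I\|\vec u\|^2dt\le CT. \tag{15}$$
By (9), $\int_I\|F(u)\|_W\,dt$ is then polynomially bounded in $T$, uniformly in $k$. Under (b) or (c) every sequence is tempered; for (b) this follows from the local theory.

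Assume a tempered sequence exists. Put
$$\vec I(a,b)=\int_a^bS(-s)(0,F(u(s)))\,ds,\qquad\vec h_0=\vec u(0)+\int_0^\infty S(-s)(0,G(s))\,ds.$$
By (7), $\langle\vec I(0,t),\vec\phi\rangle$ converges as $t\to\infty$ for each test pair. So there is $\vec h_1\in\mathcal H$ such that $\vec I(0,t)\rightharpoonup\vec h_1$ along every sequence $t\to\infty$ on which $\vec u$ is bounded. Define
$$\vec v(t)=S(t)(\vec h_0+\vec h_1),\qquad\vec R(t)=\vec I(0,t)-\vec h_1.$$
As $t\to\infty$, with errors in the norm of $\mathcal H$,
$$\vec u(t)=S(t)\big(\vec h_0+\vec I(0,t)\big)+o(1)=\vec v(t)+S(t)\vec R(t)+o(1). \tag{16}$$
For fixed $t$, the vector $-\vec R(t)$ is the weak limit of $\vec I(t,t_j)$ as $j\to\infty$.

**Lemma 6 (double Duhamel).** *If $(t_k)$ is tempered, then for $T\ge1$*
$$\limsup_k|\langle\vec R(t_k+T),\vec R(t_k-T)\rangle|\le Ce^{-cT}.$$

*Proof.* We have $\langle\vec R(t_k+T),\vec h_1\rangle\to0$. The remaining term is $\langle\vec R(t_k+T),\vec I(0,t_k-T)\rangle$, which is bounded in absolute value by
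$$\int_{t_k+T}^\infty\int_0^{t_k-T}\big|\langle\cos((s-s')D)F(u(s)),F(u(s'))\rangle\big|\,ds'ds.$$
Now use (7) and the polynomial bound on $\int\|F(u)\|_W$. ∎

**Lemma 7.** *Under (c), the family $\{u(t)\}_{t\ge0}$ is tight.*

*Proof.* Let $B_h=S(h)-1$, so that $B_h^*B_h=2-2\cos(hD)$. Let $0<h<\tau$ and $|t|\ge2\tau$. The operator $(2-2\cos hD)\cos tD$ is a second difference in $t$ of $\cos tD$. By (6) with $q=2p$, it maps $W^{\sigma,q'}$ to $L^q$ with norm at most $C_\tau e^{-c|t|}$, and $W^{\sigma+2,q'}$ to $L^q$ with norm at most $C_\tau h^2e^{-c|t|}$. By interpolation it satisfies the first bound in (7) with an extra factor $h^{2-\sigma}$. The proof of Lemma 6 then gives, for every sequence $s_k\to\infty$,
$$\limsup_k|\langle B_h\vec R(s_k+\tau),B_h\vec R(s_k-\tau)\rangle|\le C_\tau h^{2-\sigma}.$$

Let $t_k\to\infty$ and $\tau=1/(2m)$ with $m\in\mathbb N$. By (c) and pigeonholing, there is an interval $[s_k-\tau,s_k+\tau]\subset[t_k-1,t_k]$ on which $\|F(u)\|_{L^1L^2}\lesssim\tau$. Hence
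$$\limsup_k\|B_h\vec R(s_k)\|^2\lesssim\tau+C_\tau h^{2-\sigma}.$$
Put $f=u(\cdot+h)-u$. By (16),
$$\vec f(s_k)=B_h\vec v(s_k)+S(s_k)B_h\vec R(s_k)+O(\tau)+o(1).$$
Let $f_L$ be the free wave with these data at time $s_k$. On any interval $I$,
$$\|F(u(\cdot+h))-F(u)\|_{L^1(I;L^2)}\lesssim\big(\|u\|_{Y(I)}+\|u\|_{Y(I+h)}\big)^{p-1}\|f\|_{Y(I)}.$$
Split $[s_k,t_k]$ into boundedly many intervals on which the first factor is small. Then (4) gives $\|\vec f(t_k)-\vec f_L(t_k)\|\lesssim\|f_L\|_{Y([s_k,t_k])}+o(1)$. The $Y$ and $L^\infty L^{p+1}$ norms of $v$ on $[s_k,\infty)$ tend to zero. Thus
$$\limsup_{t\to\infty}\|u(t+h)-u(t)\|_{p+1}\lesssim(\tau+C_\tau h^{2-\sigma})^{1/2}.$$
Since $\tau$ can be arbitrarily small, the left side tends to $0$ with $h$.

By Fatou's lemma, for small $h$ and all large $t$, the function $u(t)$ is arbitrarily close in $L^{p+1}$ to $h^{-1}\int_0^hu(t+s)\,ds$. For fixed $h$ these averages are bounded in $L^{2p}$, by (c). Since $2p>p+1$ and $u$ is continuous in $L^{p+1}$, tightness follows. ∎

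In the rest of this section and in §5, we assume that $p<p_c$ or that (c) holds.

**Lemma 8.** *Let $(t_k)$ be tempered, let $g_k$ be isometries, and put $u_k(t)=u(t_k+t)\circ g_k$. Along a subsequence there is $Q$, either zero or a soliton, such that $u_k\to Q$ in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$ and $\vec u_k(t)\rightharpoonup\vec Q$ for all $t$.*

*Proof.* By the Rellich and Arzelà–Ascoli theorems, we may assume that $u_k\to U$ in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$ and almost everywhere, and that $\vec u_k(0)$ converges weakly. Then $F(u_k)\to F(U)$ in $L^1_{\rm loc}$. By Fatou's lemma, $U\in Y$ on compact intervals. Pass to the limit in Duhamel's formula paired with test pairs. This shows that $U$ solves (1) with $G=0$, and that $\vec u_k(t)\rightharpoonup\vec U(t)$ for all $t$.

By (15), $\int_{-T}^T\|\vec U\|^2\le CT$ for $T\ge1$. So $\vec U$ is bounded along some sequences $t_j^\pm\to\pm\infty$. If $p=p_c$, then $\{U(t)\}$ is tight by Lemma 7 and Fatou's lemma.

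By (16),
$$S(-T)\vec u(t_k+T)=\vec v(t_k)+S(t_k)\vec R(t_k+T)+o(1),$$
$$S(T)\vec u(t_k-T)=S(t_k)\vec h_0+S(t_k)\vec I(0,t_k-T)+o(1).$$
Pair these with $\vec\phi\circ g_k^{-1}$, where $\vec\phi$ is a test pair. The first terms on the right vanish in the limit, by (8). The second terms are $O(e^{-cT})$, by (7) and (15). So $|\langle S(\mp T)\vec U(\pm T),\vec\phi\rangle|\lesssim e^{-cT}$, and Theorem 4 applies. ∎

## 5. The decomposition

**Proposition 9.** *Every tempered sequence has a subsequence along which (2) holds. Along it,*
$$\|\vec u(t_k)\|^2\to\|\vec v\|^2+\sum_j\|Q_j\|_H^2,\qquad E(\vec u(t_k))\to\tfrac12\|\vec v\|^2+\sum_jE(\vec Q_j). \tag{17}$$

*Proof.* Suppose Lemma 8 has produced solitons $Q_1,\dots,Q_J$ along mutually divergent sequences $g_k^j$. We start with $J=0$. Put
$$\Sigma_k=\sum_jQ_j\circ(g_k^j)^{-1},\qquad r_k(t)=u(t_k+t)-\Sigma_k.$$
Then $r_k\circ g_k^j\to0$ in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$ for each $j$.

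Suppose that $\sup_{|t|\le T}\sup_x\|r_k(t)\|_{L^2(B(x,1))}\not\to0$ for some $T$. Along a subsequence, choose centres $x_k$ at which this quantity is bounded below. They diverge from all the $g_k^jo$, so Lemma 8, applied with $g_ko=x_k$, gives a new soliton. Divergent translates are asymptotically orthogonal in $H$. Hence
$$JN_*\le\sum_j\|Q_j\|_H^2\le\liminf\|u(t_k)\|_H^2,$$
and the process stops after finitely many steps.

Fix $T$. By (S1) and tightness, $r_k\to0$ in $L^\infty([-T,T];L^{p+1})$. By (4), $r_k$ is bounded in $Z$ on $[-T,T]$, so (5) gives $r_k\to0$ in $Y([-T,T])$. Since $Q_j\in L^{2p}$ and the centres diverge, $Pr_k\to0$ in $L^1([-T,T];L^2)$.

Put $\vec e_k=\vec u(t_k)-\vec v(t_k)-\vec\Sigma_k$. We have shown that, uniformly for $|t|\le T$,
$$\vec u(t_k+t)=\vec v(t_k+t)+\vec\Sigma_k+S(t)\vec e_k+o(1). \tag{18}$$
Comparing with (16) gives
$$S(t_k)\vec R(t_k\pm T)=\vec e_k+S(\mp T)\vec\Sigma_k+o(1).$$
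By (8), $\vec e_k\circ g_k^j\rightharpoonup0$ for every $j$. Hence
$$\langle\vec R(t_k+T),\vec R(t_k-T)\rangle=\|\vec e_k\|^2+\sum_j\langle S(-2T)\vec Q_j,\vec Q_j\rangle+o(1).$$
Let $k\to\infty$ and then $T\to\infty$. Lemma 6 and (8) give $\|\vec e_k\|\to0$, which is (2). Finally, (17) follows from (2) and (8). ∎

When $\vec u$ is bounded, $dE/dt$ is integrable, so $E_\infty$ exists. This proves Theorem 1 under (b) or (c).

## 6. Global solutions are bounded

We now show that (a) implies (b). This is clear if $\zeta=-1$, so let $\zeta=1$. Put $N(t)=1+\|\vec u(t)\|^2$. Constants in this section may depend on $u$ and $G$. The first step refines the concavity method of [Le, Ca].

**Lemma 10.** *For every compact interval $I\subset[0,\infty)$, we have $\int_IN\le C|I|\min_IN$.*

*Proof.* Let $\ell$ solve $P\ell=G$ with zero data; it is bounded in $\mathcal H$. Put $f=u-\ell$, fix $t_0\ge0$, and let $m(t)=\|f(t)-f(t_0)\|_2^2$. This is finite because $f_t\in C(L^2)$. With $\psi=\ell(t)+f(t_0)$,
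$$\tfrac12m''=\|f_t\|_2^2-\langle u-\psi,u-\ell\rangle_H+\int(u-\psi)F(u).$$
Since the energy is bounded, $\|u\|_{p+1}^{p+1}=\frac{p+1}2\|\vec u\|^2+O(1)$. In particular, $\|\psi\|_H^2+\|\psi\|_{p+1}^{p+1}\lesssim N(t_0)$. Young's inequality gives
$$m''\ge(p+3-\epsilon)\|u_t\|_2^2+(p-1-\epsilon)\|u\|_H^2-C_\epsilon N(t_0).$$
As $p>2$, it follows that
$$m''\ge5\|f_t\|_2^2+cN-A,\qquad A=CN(t_0). \tag{19}$$

Regard $m$ as a function of $s=|t-t_0|$ on one side of $t_0$. It is defined for $0\le s<T^*$, where $T^*=\infty$ on the right and $T^*=t_0$ on the left. Also $m(0)=m'(0)=0$ and $m'^2\le4m\|f_t\|_2^2$.

Suppose that $m>0$ and $(\sqrt m)'>\sqrt{2A}$ at some $s$. Then $m'^2>8Am$, and (19) gives $mm''\ge\frac98m'^2$. This makes $m'^2/m$ increase, so the condition persists. Thus $m^{-1/8}$ is concave and decreasing, and would vanish within time $8m/m'<4\sqrt{m/(2A)}$. Let $s_1$ be the infimum of such $s$. Then $\sqrt{m(s)}\le\sqrt{2A}\,s$ for $s\le s_1$, so $T^*\le5s_1$.

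For $T<T^*/5$ we therefore have $m'(T)\le4AT$. Integrating (19) gives $\int_0^TN\,ds\lesssim TN(t_0)$. It remains to treat intervals $[t_0-T,t_0]$ with $T\ge t_0/5$. For these, the forward bound from time $0$ gives $\int_0^{t_0}N\lesssim t_0\lesssim TN(t_0)$. ∎

Lemma 10 says that $N$ is a Muckenhoupt $A_1$ weight. By the reverse Hölder inequality [CF], there is $\gamma>0$ such that
$$\int_IN^{1+\gamma}\lesssim|I|\min_IN^{1+\gamma}. \tag{20}$$

Since $p\le1+\frac4{n-1}$, estimate (4) holds for $(a,b)=(\frac{2p}{3-p},2p)$. When $n=p=3$, this is $(\infty,6)$ and follows from the Sobolev inequality. Moreover,
$$\|F(u)\|_{L^1(I;L^2)}\le|I|^{\frac{p-1}2}\|u\|_{L^a(I;L^{2p})}^p.$$
A continuity argument now shows that, for small $c$, on $[t,t+c/N(t)]$ we have $N\simeq N(t)$ and $\|u\|_Y\lesssim N(t)^{1/2}$. Apply (20) to the smallest interval containing $t_0$ and $[t,t+1]$. This gives
$$N(t)^\gamma\lesssim(1+|t-t_0|)N(t_0)^{1+\gamma}.$$
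These bounds and Lemma 10 show that every sequence $t_k\to\infty$ on which $N$ is bounded is tempered.

By Lemma 10, $\liminf_{t\to\infty}N(t)<\infty$. Suppose $N$ is unbounded. Then for every large $M$ there is a sequence $t_k\to\infty$ with $\|\vec u(t_k)\|^2=M$. It is tempered, so (17) gives $M\le\frac{2(p+1)}{p-1}\sup_tE(\vec u(t))$. This fails for large $M$. Hence (b) holds, and Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

If $\zeta=1$ and $\|f\|_H^2\le N_*$, then $\|f\|_{p+1}^{p+1}\le\|f\|_H^2$. Therefore
$$E(f,g)\ge\tfrac{E_*}{N_*}\|f\|_H^2+\tfrac12\|g\|_2^2. \tag{21}$$
By continuity, $\|u(t)\|_H^2\le N_*E/E_*<N_*$ throughout the lifespan. So, for either sign, $\|\vec u(t)\|\le M$ for some $M$.

Once Theorem 1 applies, we have $J=0$ along every sequence, because there are no solitons when $\zeta=-1$ and $E<E_*$ when $\zeta=1$. This is scattering. The case $p<p_c$ is therefore finished. For $p=p_c$, it remains to bound the $Y$ norm uniformly on intervals of a fixed length in the lifespan. That gives both global existence and (c).

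We use the Euclidean theory of $\Box w=F(w)$. If $\zeta=-1$, solutions are global, with Strichartz norms bounded in terms of the energy [BG, Na]. Let $K_e$ be the Euclidean Sobolev constant. If $\zeta=1$, $\|\nabla w(0)\|_2^2<K_e^{n/2}$, and the energy is at most $\frac1nK_e^{n/2}-\eta$, then $w$ is global, with Strichartz norms bounded in terms of $\eta>0$ [KM]. Concentrating test functions shows that $K\le K_e$. Thus $N_*\le K_e^{n/2}$ and $E_*\le\frac1nK_e^{n/2}$.

Move an arbitrary space-time point to $(0,o)$. Let $\delta$ be small and $m$ large. One of the annuli $\{2^{-j}\delta<|x|<2^{1-j}\delta\}$, $1\le j\le m$, carries $\int|u(0)|^{2^*}\lesssim1/m$. Choose cutoffs adapted to this annulus, with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on the inner side and $\chi_1=0$ on the outer side. Then $\|\nabla\chi_i\|_n\lesssim1$, and
$$\sum_i\|\chi_iu(0)\|_H^2=\|u(0)\|_H^2+\sum_i\int|\nabla\chi_i|^2u(0)^2.$$
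So, with errors tending to $0$ as $m\to\infty$ uniformly in $\delta$,
$$\|\chi_iu(0)\|_H^2\le\|u(0)\|_H^2+o(1),\qquad\sum_iE(\chi_i\vec u(0))=E+o(1).$$
In the focusing case, (21) gives $E(\chi_2\vec u(0))\ge0$. Fix $m$ large. Then $\chi_1\vec u(0)$ lies below both thresholds by a fixed margin.

Transfer $\chi_1\vec u(0)$ to $\{y_0=0\}$ by the map in (10). This changes the energy and the squared gradient norm by $O(\delta)$. For small $\delta$, the Euclidean solution with these data therefore has Strichartz norms bounded independently of $\delta$ and of the base point.

By (10), $\tilde u=\Omega^{-\rho}u$ solves $\Box\tilde u=\Omega^{2/(n-2)}F(\tilde u)$. Let $\alpha$ equal this coefficient for $|y|<2\delta$ and equal $1$ elsewhere. Then $\|\alpha-1\|_\infty\to0$ as $\delta\to0$. Fix $\delta$ small. By the standard long-time perturbation argument, the solution of $\Box\bar u=\alpha F(\bar u)$ with the transferred data is global, with uniformly bounded Strichartz norms. Subdividing the time axis, we see that these norms are at most a constant times the norm of the data.

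Let $s=\frac{2(n+1)}{n-2}$. By finite speed of propagation and uniqueness in $L^s_{t,x}$, we have $\tilde u=\bar u$ in the domain of dependence of $\{\chi_1=1\}$. So there is $\tau_0>0$ such that, for all $x_0$ and all intervals $I=[t_0,t_1]$ in the lifespan with $|I|\le\tau_0$,
$$\|u\|_{L^s(I\times B(x_0,\tau_0))}\lesssim\|\vec u(t_0)\|_{(H^1\times L^2)(B(x_0,1))}.$$
Summing $s$-th powers by (3) gives $\|u\|_{L^s(I\times\mathbb H^n)}\lesssim1$.

As in [S1, §6], $\|u\|_Y^p\le\|u\|_{L^s_{t,x}}^\kappa\|u\|_{L^aL^b}^{p-\kappa}$ for some $\kappa>0$ and some admissible $(a,b)$. Split $I$ into boundedly many intervals on which the $L^s$ norm is small. Then (4) and continuity give $\|u\|_{Y(I)}\lesssim1$, as required. ∎

## 8. Proof of Theorem 3

We have $\Box(\chi w)=(\chi w)^3+g$, where
$$g=2\chi'w_t+\chi''w+(\chi-\chi^3)w^3.$$
This function lies in $L^2(\mathbb R^{1+3})$ and is supported in $t_0\le t\le t_0+\varepsilon$. Take the upper signs below in the global case and the lower signs in the blow-up case. The Minkowski metric is $e^{\pm2\tau}(-d\tau^2+g_{\mathbb H^3})$. Hence, as in [Tat],
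$$PU=U^3+G,\qquad G=e^{\pm3\tau}g,\qquad dt\,dx=e^{\pm4\tau}d\tau\,d\mu.$$

For every $\tau_1$, the part of $\operatorname{supp}U$ with $\tau\le\tau_1$ corresponds to a compact subset of the open cone. Since $w\in L^6_{\rm loc}$ there, $U\in L^6_{\rm loc}(\mathbb R;L^6(\mathbb H^3))$. Also $U$ vanishes for very negative $\tau$. By uniqueness for the linear equation, $U$ is a global solution of (1) in our sense.

In the global case, $G\in L^2$ has compact support. So $G\in L^1L^2$, and the energy is eventually constant. In the blow-up case, $\int e^{2\tau}\|G\|_2^2\,d\tau\le\|g\|_{L^2}^2$, so again $G\in L^1L^2$. Moreover,
$$\iint|GU_\tau|\,d\tau\,d\mu=\iint_{|x|<-t}|g|\,\big|(1+t\partial_t+x\cdot\nabla)(\chi w)\big|\,dt\,dx<\infty,$$
so the energy is bounded. In both cases Theorem 1(a) applies.

We have $\iint_{\rm cone}(\chi w)^4=\int\|U(\tau)\|_4^4\,d\tau$. By Theorem 1, $\|U(\tau)\|_4^4\to4\sum_jE(\vec Q_j)$, and this sum is independent of the subsequence. So the integral diverges if $J\ge1$. If $J=0$, then (4), (5) and continuity give $U\in Y([0,\infty))$, and (4) gives $U\in L^4_{\tau,x}$.

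Finally, rescaling $w$ by $\lambda_k$ translates $\tau$ by $|\log\lambda_k|$. In (18), $\vec e_k\to0$, and the radiation tends to zero locally by (8). Along a subsequence, $\Sigma_k$ converges in $H^1_{\rm loc}$ to zero or to a single soliton. This proves the last assertion. ∎

## References

* [APV] J.-P. Anker, V. Pierfelice, M. Vallarino, *The wave equation on hyperbolic spaces*, J. Differential Equations 252 (2012).
* [ASS] S. Alexakis, V. Schlue, A. Shao, *Unique continuation from infinity for linear waves*, Adv. Math. 286 (2016).
* [BG] H. Bahouri, P. Gérard, *High frequency approximation of solutions to critical nonlinear wave equations*, Amer. J. Math. 121 (1999).
* [BBMW] P. Bizoń, P. Breitenlohner, D. Maison, A. Wasserman, *Self-similar solutions of the cubic wave equation*, Nonlinearity 23 (2010).
* [Ca] T. Cazenave, *Uniform estimates for solutions of nonlinear Klein–Gordon equations*, J. Funct. Anal. 60 (1985).
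* [CHS] X. Chen, J. Holmer, S. Shen, *A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation*, arXiv:2611.17291.
* [CF] R. Coifman, C. Fefferman, *Weighted norm inequalities for maximal functions and singular integrals*, Studia Math. 51 (1974).
* [DZ] R. Donninger, A. Zenginoğlu, *Nondispersive decay for the cubic wave equation*, Anal. PDE 7 (2014).
* [DJKM] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, *Soliton resolution along a sequence of times for the focusing energy critical wave equation*, Geom. Funct. Anal. 27 (2017).
* [DKM] T. Duyckaerts, C. Kenig, F. Merle, *Classification of radial solutions of the focusing, energy-critical wave equation*, Camb. J. Math. 1 (2013).
* [DN] T. Duyckaerts, G. Negro, *Global solutions with asymptotic self-similar behaviour for the cubic wave equation*, arXiv:2304.09567.
* [IK] A. Ionescu, S. Klainerman, *Uniqueness results for ill-posed characteristic problems in curved space-times*, Comm. Math. Phys. 285 (2009).
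* [JL] J. Jendrej, A. Lawrie, *Soliton resolution for the energy-critical nonlinear wave equation in the radial case*, Ann. PDE 9 (2023).
* [JLS] J. Jendrej, A. Lawrie, W. Schlag, *Continuous in time bubble decomposition for the harmonic map heat flow*, Forum Math. Pi (2025).
* [KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation*, Acta Math. 201 (2008).
* [KRS] C. Kenig, A. Ruiz, C. Sogge, *Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators*, Duke Math. J. 55 (1987).
* [LOS] A. Lawrie, S.-J. Oh, S. Shahshahani, *Profile decompositions for wave equations on hyperbolic space with applications*, arXiv:1410.5847.
* [Le] H. Levine, *Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$*, Trans. AMS 192 (1974).
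* [MS] G. Mancini, K. Sandeep, *On a semilinear elliptic equation in $\mathbb H^n$*, Ann. Sc. Norm. Super. Pisa 7 (2008).
* [MZ1] F. Merle, H. Zaag, *Determination of the blow-up rate for a critical semilinear wave equation*, Math. Ann. 331 (2005).
* [MZ2] F. Merle, H. Zaag, *Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension*, Amer. J. Math. 134 (2012).
* [Na] K. Nakanishi, *Scattering theory for the nonlinear Klein–Gordon equation with Sobolev critical power*, IMRN (1999).
* [S1] R. Shen, *Energy-critical semi-linear shifted wave equation on the hyperbolic spaces*, arXiv:1408.0331.
* [S2] R. Shen, *A semi-linear energy critical wave equation with applications*, arXiv:1501.00323.
* [SS] R. Shen, G. Staffilani, *A semi-linear shifted wave equation on the hyperbolic spaces with application on a quintic wave equation on $\mathbb R^2$*, arXiv:1402.3879.
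* [Tao] T. Tao, *A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations*, Dyn. PDE 4 (2007).
* [Tat] D. Tataru, *Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation*, Trans. AMS 353 (2001).
* [WZ] C. Wang, X. Zhang, *An alternative proof of Tataru's dispersive estimates*, arXiv:2203.16191.
* [Z] H. Zaag, *Soliton resolution at blow-up for the subconformal nonlinear wave equation*, arXiv:2609.17245.
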